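\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\def\leq{\leqslant}
\def\geq{\geqslant}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\LL}{\mathcal L}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ex}[thm]{Example}

\begin{document}

\title[Alexander polynomials and singularities]{Alexander polynomials of Hurwitz curves and the singularities needed to realize them}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Kulikov's conjectural description of the Alexander polynomials of Hurwitz curves. In the irreducible case we realize each polynomial with singularities that depend only on the orders of its roots. For algebraic curves this is impossible: the multiplicity of a root $\zeta\neq1$ is less than $12M$, where $M$ is the largest multiplicity of a singular point. For algebraic curves with only nodes and cusps it is at most $12$, whatever the degree.
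\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

Kulikov \cite{Ku2} determined the Alexander polynomials of irreducible Hurwitz curves and conjectured the answer for reducible ones. We begin with the definitions.

Fix a linear projection of $\CP^2$ from a point $p_\infty$, written $(u,v)\mapsto u$ in two affine charts. A \emph{Hurwitz curve} $\bar H\not\ni p_\infty$ of degree $d$ is given in each chart by a monic polynomial of degree $d$ in $v$ whose coefficients are smooth functions of $u$. Multiple roots may occur only for finitely many $u$, and near each of them $\bar H$ must be complex analytic. Every reduced algebraic curve missing $p_\infty$ is a Hurwitz curve. Put $H=\bar H\cap\C^2$, where the line at infinity is a generic fibre.

A \emph{$C$-group} is a group $G$ with a finite presentation whose relations have the form $x_i=wx_jw^{-1}$. The conjugates of the $x_i$ are its \emph{$C$-generators}. It has $n+1$ \emph{components} if $G/G'\simeq\Z^{n+1}$, and it is \emph{irreducible} if $n=0$. It is a \emph{Hurwitz $C$-group} if some generating sequence of $C$-generators has central product. The groups $\pi_1(\C^2\setminus H)$, with the meridians as $C$-generators, are exactly the Hurwitz $C$-groups \cite{Ku1}. The curve and its group have the same number of components.

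Let $N$ be the kernel of the map $G\to\Z$ sending all $C$-generators to $1$. Conjugation by a $C$-generator makes $A=N/N'$ a module over $\Lambda=\Z[t,t^{-1}]$, the \emph{Alexander module}. The characteristic polynomial $\Delta(t)$ of this action on $A\otimes\C$ is the \emph{Alexander polynomial}. As in \cite{Ku2}, its leading coefficient is $(-1)^{\deg\Delta}$. The following is known.
\begin{itemize}
\item[($i$)] The roots of $\Delta$ are $d$-th roots of unity \cite{GK}.
\item[($ii$)] The polynomials of irreducible Hurwitz curves are the products $P$ of cyclotomic polynomials with $P(1)=1$ \cite{Ku2}. Their modules are described in \cite{Ku3}.
\item[($iii$)] The realizations in \cite{Ku1,Ku2}, and the more economical ones of Suciu \cite{Su}, use singular points whose multiplicity is the number of generators in a presentation. It is unbounded even for the powers of $t^2-t+1$.
\item[($iv$)] For algebraic curves with only nodes and cusps, the exponent of $t^2-t+1$ has upper bounds linear in $d$ \cite{CL,Kl}, and it can equal $4$ \cite{CL}. Libgober \cite{Li2} records as open the question whether it has a bound independent of $d$.
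\end{itemize}

Our first theorem proves Conjecture 0.4 of \cite{Ku2}.

\begin{thm}\label{all}
A polynomial $P\in\Z[t]$ with leading coefficient $(-1)^{\deg P}$ is the Alexander polynomial of a Hurwitz curve if and only if its roots are roots of unity and no root of prime power order has greater multiplicity than the root $1$.

More precisely, a finitely generated $\Lambda$-module $A$ is the Alexander module of a Hurwitz curve with $n+1$ components if and only if $A/(t-1)A\simeq\Z^n$ and $(t^e-1)A=0$ for some $e\geq1$.
\end{thm}

Its proof is short. Most of the paper concerns the singularities that a given polynomial requires. A singular point is \emph{ordinary} if its branches are smooth and pairwise transversal, and \emph{simple} if it has type $A_n$, $D_n$ or $E_n$.

\begin{thm}\label{real}
Let $e\geq2$, and let $P\in\Z[t]$ satisfy $P(1)=1$ and have only $e$-th roots of unity as roots. Then $P$ is the Alexander polynomial of an irreducible Hurwitz curve whose singular points are all ordinary of multiplicity $2e$. Moreover, every irreducible $C$-group in which the $e$-th powers of the $C$-generators are central is the group of such a curve.
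\end{thm}

\begin{thm}\label{hur}
Let $\zeta\neq1$ be a root of the Alexander polynomial of a Hurwitz curve of degree $d$. Let $e$ be its order and $r$ its multiplicity.
\begin{itemize}
\item[($a$)] If all singular points are ordinary of multiplicity less than $2e$, then $r<e(e-2)$.
\item[($b$)] If all singular points are simple, then $r\leq22$.
\item[($c$)] If the singular points are nodes and $k$ cusps, then $k\geq\dfrac{r\,d^2}{3(r+1)}$.
\end{itemize}
\end{thm}

Part ($a$), applied to powers of the cyclotomic polynomial $\Phi_e$, shows that the number $2e$ in Theorem \ref{real} is optimal whenever $e$ is not a prime power. For prime powers the only polynomial in question is $P=1$.

\begin{thm}\label{alg}
Let $\bar H$ be a reduced plane algebraic curve of degree $d$ and class $d^*$, whose singular points have multiplicity at most $M$. Let $r$ be the multiplicity of a root $\zeta\neq1$ of its Alexander polynomial. Then
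$$(r+1)(d+d^*)\leq d^2\qquad\text{and}\qquad r<12M.$$
If $\bar H$ has only nodes and cusps, then $r\leq12$.
\end{thm}

The last statement answers the question in ($iv$). By \cite{CL,Kl}, it also bounds by $24$ the Mordell--Weil rank of the elliptic threefold $y^2=x^3+f$, where $f=0$ is such a curve of degree divisible by $6$. Theorem \ref{hur}($c$) is a bound of the shape expected by Kloosterman \cite{Kl}. For algebraic curves and $r=1$ it is classical; see \cite{No,Kl}. For line arrangements, the case $e=3$ of Theorem \ref{hur}($a$) is due to Papadima and Suciu \cite{PS2}, and Xie, Yu and Zheng \cite{XYZ} have bounded the orders of the roots.

Theorems \ref{all} and \ref{real} are proved in sections 1 and 2. Section 3 establishes an inequality valid for all Hurwitz curves, and section 4 deduces Theorems \ref{hur} and \ref{alg} from it. The examples in section 5 show that Theorem \ref{hur}($c$) is sharp for $r\leq3$ and that the linear growth in $M$ is optimal. We do not determine the largest $r$ for algebraic curves with nodes and cusps; it lies between $4$ and $12$.

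\section{Alexander modules of Hurwitz $C$-groups}

Here we prove Theorem \ref{all}. The construction below is a variant of Kawauchi's realization of the modules of surface links \cite{Ka}. The reduction modulo $p$ is the idea behind the modular inequalities of \cite{PS1,CM}.

Let $G$ be a $C$-group with generators $x_0,\dots,x_m$. Its module $A$ is generated by the classes $\varepsilon_i$ of $x_0^{-1}x_i$. Since $G/N'=A\rtimes\Z$, we have
$$G/G'\simeq A/(t-1)A\oplus\Z .$$
A product of $d$ $C$-generators acts on $A$ as $t^d$. If it is central, then $(t^d-1)A=0$. So the conditions on $A$ are necessary.

Conversely, let $A$ satisfy them. Choose generators $a_1,\dots,a_m$ such that $a_1,\dots,a_n$ give a basis of $A/(t-1)A$ and the others lie in $(t-1)A$. The free group on $x_0,\dots,x_m$ has Alexander module $\Lambda^m$, with basis $\varepsilon_1,\dots,\varepsilon_m$. Let $K$ be the kernel of the map $\varepsilon_i\mapsto a_i$.

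For each $i>n$, $K$ contains an element $\varepsilon_i-(t-1)b_i$. Modulo these, every element of $K$ lies in $(t-1)\Lambda^m$, because $a_1,\dots,a_n$ are independent modulo $t-1$. As $\varepsilon_0=0$, it follows that $K$ is generated by finitely many elements $\varepsilon_i-(t-1)b$ with $0\leq i\leq m$. For each of them impose the relation $x_i=wx_0w^{-1}$, where the word $w$ represents $b$. This gives a $C$-group with module $A$.

In $A\rtimes\Z$ the element $x_i^e$ commutes with $A$ and with $x_i$, so it is central. Hence adding the relations $[x_i^e,x_j]=1$ does not change the module. Now $x_0^e\cdots x_m^e$ is central, and we have a Hurwitz $C$-group. This proves the second statement.

Let $A$ be such a module. Since $t$ has finite order, it is semisimple on $A\otimes\C$. So the root $1$ has multiplicity $n$, and the multiplicity of a root $\zeta$ is the rank of the $\Z[\zeta]$-module $A_\zeta=A\otimes_\Lambda\Z[\zeta]$. If $\zeta$ has order $p^k$, then
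$$A_\zeta/(1-\zeta)A_\zeta=A/(p,t-1)A\simeq\mathbb F_p^{\,n},$$
and therefore $\rk A_\zeta\leq n$.

Finally, a polynomial satisfying the conditions is, up to sign, a product of $n$ squarefree polynomials divisible by $t-1$ and of cyclotomic polynomials taking the value $1$ at $t=1$. The direct sum of the modules $\Lambda/(\Psi)$ over these factors $\Psi$ realizes it. This last implication is Theorem 0.2 of \cite{Ku2}. \qed

\section{Irreducible Hurwitz curves with ordinary singular points}

We prove Theorem \ref{real}. By section 1, $P$ is the polynomial of an irreducible $C$-group $G$ in which $c^e$ is central for every $C$-generator $c$. So it suffices to prove the second statement. We use a form of Kulikov's doubling formula \cite{Ku1}. Twisting parallel sheets by a braid, which underlies (\ref{s}) below, is an idea from \cite{ADK,Ku1,Su}.

The braid group $B_n$ acts on tuples in $G^n$ from the right, with $\sigma_i$ replacing $(x_i,x_{i+1})$ by $(x_{i+1},x_{i+1}^{-1}x_ix_{i+1})$. Denote the full twist by $\Theta_n$. Suppose that $\Theta_n$ is written as a product of conjugates of $\sigma_1$ and $\Theta_{2e}$. This factorization is the braid monodromy of a Hurwitz curve of degree $n$ whose singular points are ordinary of multiplicity $2e$. Its group has generators $\xi_1,\dots,\xi_n$, and the relations say that each factor fixes the tuple $(\xi_1,\dots,\xi_n)$; see \cite{KK,Ku1}.

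A \emph{band} from $a$ to $b>a$ is a half twist
$$\lambda\sigma_a\lambda^{-1},\qquad \lambda=\sigma_{b-1}^{\pm1}\cdots\sigma_{a+1}^{\pm1}.$$
If all exponents are $+1$, it gives the relation $\xi_a=\xi_b$. If only $\sigma_l$ has exponent $-1$, it gives $\xi_a=\xi_l\xi_b\xi_l^{-1}$.

For a tuple $x$ of $C$-generators, let $\Gamma_x$ be its stabilizer. Let $P_x$ be the monoid generated by those conjugates of $\sigma_1$ and $\Theta_{2e}$ that lie in $\Gamma_x$. For $g,g'\in\Gamma_x$, write $g\succcurlyeq g'$ if $g\in g'P_x$. This relation is transitive. Such inequalities can be multiplied, because $P_x$ is invariant under conjugation in $\Gamma_x$.

Suppose that $x$ consists of $k$ blocks of length $m$, each with central product. Write $a_{(i)}$ for a braid $a\in B_m$ acting on the $i$-th block, and put $T_i=(\Theta_m)_{(i)}$. Let $s_i$ be the positive crossing of the blocks $i$ and $i+1$. Then $T_i$ fixes $x$, and $s_i$ interchanges two blocks of $x$ without altering them. Conjugation by $s_i$ interchanges $a_{(i)}$ and $a_{(i+1)}$, and
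\begin{equation}\label{cable}
\Theta_{km}=(s_1\cdots s_{k-1})^k\,T_1\cdots T_k .
\end{equation}

\begin{lem}\label{double}
The braid $\tau_i=s_iT_{i+1}^{-1}$ is a product of $m$ bands, whose relations identify the blocks $i$ and $i+1$ entry by entry. If both blocks of $x$ equal $y$, then
\begin{equation}\label{s}
s_i\succcurlyeq T_{i+1}\,a_{(i)}\,a_{(i+1)}^{-1}\qquad\text{for every }a\in\Gamma_y .
\end{equation}
\end{lem}

\begin{proof}
Take $i=1$, and put $\lambda_j=\sigma_{m+j-1}\cdots\sigma_{j+1}$ and $\delta_j=\lambda_j\sigma_j$. Then $s_1=\delta_1\cdots\delta_m$ and $\lambda_j\delta_{j+1}=\delta_{j+1}\lambda_{j+1}$. Hence
$$\prod_{j=1}^m\lambda_j\sigma_j\lambda_j^{-1}=\delta_1\cdots\delta_m\lambda_m^{-m}=s_1T_2^{-1}.$$
For equal blocks this gives $\tau_1\in P_x$. Conjugating by $a_{(2)}$, we get $s_1a_{(1)}^{-1}a_{(2)}T_2^{-1}\in P_x$.
\end{proof}

\begin{lem}\label{comm}
Let $y$ have length $m$ and central product, and let $g$ be a product of $K$ commutators in $\Gamma_y$. If $x$ consists of $k\geq3K+2$ copies of $y$, then
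$$\Theta_{km}\succcurlyeq\tau_1\cdots\tau_{k-1}\,\bigl(\Theta_m^{k^2}g\bigr)_{(1)} .$$
\end{lem}

\begin{proof}
By (\ref{cable}),
$$\Theta_{km}=\tau_1\cdots\tau_{k-1}\,T_k^{k-1}(s_1\cdots s_{k-1})^{k-1}T_1\cdots T_k .$$
Apply (\ref{s}) to each of the $(k-1)^2$ letters $s_i$, with the following choices. For a commutator $aba^{-1}b^{-1}$ in $g$, use the elements $a$, $b$, $(ba)^{-1}$ at three successive occurrences of $s_1$. They contribute this commutator on the first block and the identity on the second. In the last factor $s_1\cdots s_{k-1}$ use powers of $\Theta_m$, chosen so that the total exponents of $T_2,\dots,T_k$ vanish. Everywhere else use the identity. The exponent of $T_1$ is then $(k-1)+(k-1)^2+k=k^2$.
\end{proof}

We now construct the curve. After adding generators, we can present $G$ by $C$-generators $c_1,\dots,c_n$ and relations $c_i=c_lc_jc_l^{-1}$. Call the tuple $(c_i,\dots,c_i)$ of length $e$ a \emph{pack of index $i$}. Its product is central. Put $s=3n$. Let $y$ consist of the packs of indices $1,\dots,n$, taken in three periods, followed by $3s$ packs of index $1$. Its length is $m=4se$. Denote by $t_1,\dots,t_{4s}$ the full twists of the packs.

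Let $w\in P_y$ be the product of the following half twists:
\begin{itemize}
\item the generators $\sigma_i$ inside the packs;
\item for any two packs of equal index, the band that identifies the last entry of the earlier pack with the first entry of the later one;
\item for each relation $c_i=c_lc_jc_l^{-1}$, a band giving this relation, from the last entry of pack $i$ in the first period to the first entry of pack $j$ in the third.
\end{itemize}
The relations given by the factors of $w$ define $G$.

A band of the second or third kind, together with the generators inside its two packs, forms a chain of $2e-1$ half twists. The chain defines a homomorphism $B_{2e}\to\Gamma_y$. So its members are conjugate in $\Gamma_y$, and so are the full twists of the two packs. Since $G$ is irreducible, the bands connect all the packs. Thus all $t_i$ are conjugate in $\Gamma_y$, and all factors of $w$ are conjugate in $\Gamma_y$ to $\sigma_1$. If $w$ has $b$ factors, it follows that $\sigma_1^{-b}w\in\Gamma_y'$.

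Apply (\ref{cable}) to $y$, with the packs as blocks. It gives
$$\Theta_m=\prod_{i<j}A_{ij}\prod_it_i,\qquad A_{ij}=(s_{j-1}\cdots s_{i+1})s_i^2(s_{j-1}\cdots s_{i+1})^{-1},$$
with the pure braid generators $A_{ij}$ in the standard order. The braid $A_{ij}t_it_j$ fixes $y$ and is conjugate to $\Theta_{2e}$. Hence $A_{ij}\succcurlyeq t_i^{-1}t_j^{-1}$. If $i>s$, the packs $i,\dots,j$ are equal, and (\ref{s}) with $a=1$ and $a=\Theta_e$ gives $A_{ij}\succcurlyeq t_it_j$. Therefore $\Theta_m\succcurlyeq\prod t_i^{n_i}$, where
$$\sum n_i=4s+3s(3s-1)-s(s-1)-6s^2=2s^2+2s>0 .$$

The $t_i$ commute, and $t_1$ is a product of generators of the first pack. So for $k^2\geq b$ we have
$$\Theta_m^{k^2}\succcurlyeq t_1^{k^2\sum n_i}g_k\succcurlyeq\sigma_1^bg_k,\qquad g_k=\prod_it_i^{k^2n_i}t_1^{-k^2n_i}.$$
Each factor of $g_k$ is a single commutator in $\Gamma_y$. Thus $g=g_k^{-1}\sigma_1^{-b}w$ is a product of $K$ commutators, with $K$ independent of $k$. Also $\Theta_m^{k^2}g\succcurlyeq w$. For large $k$, Lemma \ref{comm} now gives
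$$\Theta_{km}\in\tau_1\cdots\tau_{k-1}\,w_{(1)}\,P_x .$$

Consider the Hurwitz curve of this factorization. All factors fix $x$, so $\xi_i\mapsto x_i$ defines an epimorphism from its group to $G$. The factors of the $\tau_i$ identify all $k$ blocks of generators, and the factors of $w$ impose the relations of $G$. Hence the epimorphism is an isomorphism. \qed

\section{An inequality for the roots of the Alexander polynomial}

Let $\bar H$ be any Hurwitz curve of degree $d$. It remains a Hurwitz curve when $p_\infty$ is moved slightly. So we assume that no fibre is tangent to a branch at a singular point.

Fix $\zeta\neq1$ with $\zeta^d=1$. Let $\LL$ be the rank one local system on $U=\CP^2\setminus\bar H$ with monodromy $\zeta$ around every meridian, and put $V=H^1(U,\LL)$. Let $\ell$ be a generic line through $p_\infty$. Since $H^0(\ell\cap U,\LL)=0$, deleting $\ell$ does not change $V$. By semisimplicity, $\dim V$ is therefore the multiplicity $r$ of $\zeta$ in $\Delta$.

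The group $\pi_1(\ell\cap U)$ maps onto $\pi_1(U)$. So $V$ embeds in the space $H^1(\ell\cap U,\LL)=H^1_c(\ell\cap U,\LL)$, and $r\leq d-2$. Define a Hermitian form on $V$ by
$$h(a)=\sqrt{-1}\int_\ell a\cup\bar a .$$

For $p\in\bar H$, let $U_p$ be the intersection of $U$ with a small ball around $p$, and put $\rho_p=\dim H^1(U_p,\LL)$. This is the dimension of the $\zeta$-eigenspace of the local monodromy. It vanishes at smooth points.

Let $p$ be a singular point of multiplicity $m_p$ and Milnor number $\mu_p$, with Puiseux roots $v_1(u),\dots,v_{m_p}(u)$. For $\tau\geq0$, the classes of the equivalence relation $\ord(v_i-v_j)>\tau$ are the \emph{clusters of level $\tau$}. Put
$$\nu_p=\int_0^\infty\sum_{K\text{ of level }\tau}\frac{\rho_K}{\rho_K+1}\,|K|^2\,d\tau,\qquad\rho_K=\min(|K|-1,\rho_p).$$
Each summand is at most $|K|(|K|-1)$. By the classical formula for the order of the discriminant,
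\begin{equation}\label{kappa}
\nu_p\leq\sum_{i\neq j}\ord(v_i-v_j)=\mu_p+m_p-1=:\kappa_p .
\end{equation}
The exponent sum of the braid monodromy gives $\sum\kappa_p\leq d(d-1)$. For an algebraic curve the difference is the class $d^*$.

\begin{prop}\label{main}
If $s$ is the rank of $h$, then $\displaystyle\frac{s}{s+1}\,d^2\leq\sum_p\nu_p$.
\end{prop}

\begin{proof}
\emph{Step 1: separating the sheets.} Blow up $p_\infty$. Pull the resulting ruled surface back along a connected Galois branched covering $B\to\CP^1$, of degree $n$, over which $\bar H$ splits into $d$ sections. The sections are holomorphic near their intersection points. Blow up intersection points repeatedly until the sections are disjoint. We obtain a surface $S$ and a map $\varphi:S\to\CP^2$.

For each centre $q$, let $e_q$ be the class of its total exceptional divisor and $m_q$ the number of sections through it. Let $L$ be the pullback of the class of a line, and put $E_\infty=\varphi^{-1}(p_\infty)$. The classes $L$, $E_\infty$, $e_q$ form an orthogonal basis of $H^2(S,\C)$, with $L^2=n$ and $e_q^2=-1$. The union $\widetilde H$ of the strict transforms of the sections has class $dL-\sum m_qe_q$.

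If $q$ lies over $p\in\bar H$, put $\rho_q=\min(m_q-1,\rho_p)$. Let $p$ be singular, and let $B$ have ramification index $b$ over its projection. At each of the $n/b$ corresponding points of $B$, the centres of depth $j\geq0$ over $p$ correspond to the clusters with at least two elements of any fixed level in $[j/b,(j+1)/b)$. Hence
\begin{equation}\label{sum}
\sum_q\frac{\rho_q}{\rho_q+1}\,m_q^2=n\sum_p\nu_p .
\end{equation}

\emph{Step 2: two identities.} The set $D=\varphi^{-1}(\bar H)$ has normal crossings. Let $D'\supset\widetilde H$ be the union of its components around which the pullback of $\LL$ has nontrivial monodromy. Then $\LL$ extends to $W=S\setminus D'$, and there is an exact sequence
$$0\to H^1(W,\LL)\to H^1(S\setminus D,\LL)\to\bigoplus_{E}H^0(E\cap W,\LL)\to H^2(W,\LL),$$
where $E$ runs over the other components of $D$. A summand vanishes if $E$ meets $D'$. The remaining $E$ form trees of exceptional spheres, on which $\LL$ is trivial. Their intersection matrix is negative definite, so the last map is injective. Thus every class in $V$ extends uniquely to $W$.

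Near a point of $D'$, the set $W$ has the homotopy type of a circle or a torus, and $\LL$ is nontrivial on it. So the local cohomology vanishes, that is, $Rj_*\LL=j_!\LL$ for the inclusion $j:W\to S$. In particular $H^1(W,\LL)=H^1_c(W,\LL)$. For $a,a'\in V$ we can therefore define
$$F(a,a')=\sqrt{-1}\;a\cup\bar a'\in H^2(S,\C).$$
This class has the following property.

\smallskip
$(*)$ \emph{If $O\subset S$ is open and $a$ vanishes on $O\setminus D$, then $F(a,a')$ vanishes on $O$ for every $a'$.}
\smallskip

\noindent Indeed, $H^1(O,j_!\LL)=H^1(O\cap W,\LL)$ embeds in $H^1(O\setminus D,\LL)$.

Applying $(*)$ to the preimage of a ball around $p_\infty$, we get $F\cdot E_\infty=0$. The value of $F$ on a fibre is $h$. Hence
$$F(a,a)=h(a)L-\sum_qh_q(a)e_q,$$
where the $h_q=F\cdot e_q$ are Hermitian forms on $V$. We have $F(a,a)^2=0$, because $a\cup a=0$. We have $F(a,a)\cdot\widetilde H=0$, because $F(a,a)$ is compactly supported in $W$. So for all $a\in V$,
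\begin{equation}\label{ident}
n\,h(a)^2=\sum_qh_q(a)^2,\qquad nd\,h(a)=\sum_qm_qh_q(a).
\end{equation}

\emph{Step 3: $\rk h_q\leq\rho_q$.} Let $O\subset S$ be the preimage of a small bidisc around $q$, adapted to the ruling. The class $e_q$ is represented by a cycle in $O$. By $(*)$, $\rk h_q$ is at most the rank of the restriction $V\to H^1(O\setminus D,\LL)$. This map factors through $H^1(U_p,\LL)$, so $\rk h_q\leq\rho_p$.

Delete the central fibre from $O\setminus D$. Restriction to the remaining set is injective on $H^1$. That set is a bundle over a punctured disc, with fibre a disc with $m_q$ punctures. On this fibre $H^0(\LL)=0$ and $\dim H^1(\LL)=m_q-1$. The Wang sequence now gives $\dim H^1(O\setminus D,\LL)\leq m_q-1$.

\emph{Step 4: averaging.} We may assume $s>0$. Restrict all the forms to an $s$-dimensional subspace on which $h$ is nondegenerate.

Suppose first that $h$ is definite. After a change of sign of all the forms, it is the standard form on $\C^s$. We take moments, as in the proof of the Welch bound \cite{We}. For a standard complex Gaussian vector $a$ and a Hermitian form $g$, the mean of $g(a)$ is $\tr g$, and the mean of $g(a)^2$ is $(\tr g)^2+\tr g^2$. Also $(\tr g)^2\leq\rk g\cdot\tr g^2$. Thus (\ref{ident}) gives
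$$ns(s+1)\geq\sum_{\rho_q>0}\frac{\rho_q+1}{\rho_q}(\tr h_q)^2,\qquad nds=\sum_{\rho_q>0}m_q\tr h_q .$$
By the Cauchy--Schwarz inequality and (\ref{sum}),
$$(nds)^2\leq ns(s+1)\cdot n\sum\nu_p,$$
as required.

Suppose now that $h$ is indefinite. By (\ref{ident}), each $h_q$ vanishes on the null cone of $h$. So $h_q=c_qh$ for a real number $c_q$. Then $n=\sum c_q^2$ and $nd=\sum m_qc_q$, whence $nd^2\leq\sum_{c_q\neq0}m_q^2$. If $c_q\neq0$, then $\rho_q\geq s$. The claim again follows from (\ref{sum}).
\end{proof}

\section{Bounds independent of the degree}

To prove Theorems \ref{hur} and \ref{alg}, we first show that $h$ is nondegenerate, so that $s=r$. We then bound $\sum\nu_p$ from above.

Replace the local Weierstrass equation $f=0$ at each singular point by $f=\epsilon\chi(u)$, where $\chi$ is a cut-off function and $\epsilon$ is small. This gives a smooth Hurwitz curve $\bar H'$. It is connected and has genus $(d-1)(d-2)/2$.

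The first part of the next lemma also follows from the results of \cite{AG} or \cite{LLS}. We give an independent proof.

\begin{lem}\label{inj}
For a smooth Hurwitz curve, $V=0$. For any Hurwitz curve, the restriction $V\to\bigoplus_pH^1(U_p,\LL)$ to the singular points is injective.
\end{lem}

\begin{proof}
Let $\bar H$ be smooth and $V\neq0$, so that $d\geq3$. Let $e$ be the order of $\zeta$. Choose a prime $l\equiv1\pmod e$ and reduce $\Z[\zeta]$ to $\mathbb F_l$. The first cohomology remains nonzero. A nonzero class gives an action of $\pi_1(U)$ on $\mathbb F_l$ with no common fixed point, in which the meridians act by $z\mapsto\zeta z+b$. The image is nonabelian, so it contains a nontrivial translation and is transitive.

Let $Y\to\CP^2$ be the corresponding connected branched covering. After rescaling $v$, the curve $\bar H$ is symplectic, and therefore $Y$ is symplectic \cite{Go}. A meridian has exactly one fixed point. So one component $\Sigma$ of the preimage of $\bar H$ is an unramified copy of $\bar H$, with $\Sigma^2=d^2$. The other components are disjoint from $\Sigma$ and also have positive square. Thus $b^+(Y)\geq2$.

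By Taubes \cite{Ta}, $Y$ has a nonzero Seiberg--Witten invariant. The adjunction inequality \cite{KM} then gives $2g(\Sigma)-2\geq\Sigma^2$. This reads $d^2-3d\geq d^2$, a contradiction.

In general, let $a\in V$ vanish on all $U_p$. Represent it by a closed $\LL$-valued form that vanishes near the singular points. The same form defines a class for the smoothing $\bar H'$, and that class is zero. So $a$ vanishes on a generic fibre, and hence $a=0$.
\end{proof}

A simple singularity has a weighted homogeneous equation $f(x,y)$ of degree $1$, with weights satisfying $w_1+w_2>1/2$. For an ordinary point of multiplicity $m$, let $f$ be the equation of the tangent cone, so that $w_1=w_2=1/m$. Write $\zeta=\exp(2\pi\sqrt{-1}\,\alpha)$ with $0<\alpha<1$.

\begin{lem}\label{nondeg}
The form $h$ is nondegenerate in each of the following cases:
\begin{itemize}
\item[($i$)] $\bar H$ is algebraic;
\item[($ii$)] every singular point is simple or ordinary and satisfies $w_1+w_2>1-\alpha$.
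\end{itemize}
\end{lem}

\begin{proof}
Let $X$ be an equivariant resolution of the $d$-fold cyclic covering branched along $\bar H$. Then $V$ is the eigenspace $H^1(X,\C)_\zeta$ of a generator of the deck group. This follows from negative definiteness as in Step 2; see also \cite{Li1,GK}.

In case ($i$) we have $V=V^{1,0}\oplus V^{0,1}$. This space embeds, compatibly with Hodge types, in the cohomology of the preimage of $\ell$. So the two summands are $h$-orthogonal, and $h$ is definite on each.

In case ($ii$), the pullback of $[\bar H]=d[\ell]$ to $X$ is a combination, with positive coefficients, of the ramification curves and all the exceptional curves. The ramification curves are fixed pointwise, so each $a\in V$ vanishes on them. The exceptional set over $p$ is a tree of curves. All of them are rational except possibly $C_p=(\{z^d=f\}\setminus0)/\C^*$. Therefore
$$h(a)=\sum_pb_p\,\sqrt{-1}\int_{C_p}a\cup\bar a,\qquad b_p>0 .$$

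The holomorphic differentials on $C_p$ are spanned by
$$x^{i-1}y^{j-1}(w_1x\,dy-w_2y\,dx)/z^k,\qquad i,j\geq1,\quad k/d=iw_1+jw_2<1$$
(see \cite{St}). Their eigenvalues are $\exp(2\pi\sqrt{-1}\,k/d)$. Since $k/d>1-\alpha$, none of these equals $\bar\zeta$. So $a|_{C_p}$ has type $(1,0)$, and $h(a)\geq0$. If $h(a)=0$, then $a$ vanishes on all the exceptional trees, hence on all $U_p$. By Lemma \ref{inj}, $a=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hur}]
As $\Delta\in\Z[t]$, we may replace $\zeta$ by any primitive $e$-th root of unity.

($a$) Take $\alpha=1-1/e$. Lemma \ref{nondeg} applies, since $2/m>1/e$. At an ordinary point of multiplicity $m$, we have $\rho_p=m-2$ if $e\mid m$ and $\rho_p=0$ otherwise. So only the points with $m=e$ contribute, and for them
$$\nu_p=\frac{e-2}{e-1}\,e^2=\Bigl(1-\frac1{(e-1)^2}\Bigr)\kappa_p .$$
Since $\sum\kappa_p<d^2$, Proposition \ref{main} excludes $e=2$ and gives $r+1<(e-1)^2$.

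($b$), ($c$) Choose $\alpha\in[1/2,5/6]$. For $e>2$ its numerator can be taken to be $(e+1)/2$, $e/2+1$ or $e/2+2$, according as $e$ is odd, $e\equiv0$ or $e\equiv2\pmod4$. Lemma \ref{nondeg} applies, and so
\begin{equation}\label{r}
\frac r{r+1}\,d^2\leq\sum\nu_p .
\end{equation}

The spectral numbers of a simple singularity are $\frac12+\frac jc$, where $c$ is the Coxeter number and $j$ runs over the exponents. We have $\rho_p=1$ if $\alpha$ is one of these numbers, and $\rho_p=0$ otherwise. When $\rho_p=1$, the Puiseux roots give
$$\begin{array}{c|ccccc}
&A_n&D_n&E_6&E_7&E_8\\ \hline
\nu_p&n+1&n+1/2&6&27/4&15/2
\end{array}$$
A node has $\rho_p=0$. This proves ($c$).

Let $n_p$ be the number of spectral numbers of $p$ that are at least $\alpha$. We claim that
\begin{equation}\label{np}
n_p\geq(\tfrac32-\alpha)\,\nu_p .
\end{equation}
We may assume that $\alpha=\frac12+\frac jc$, so that $\frac32-\alpha=1-\frac jc$.
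\begin{itemize}
\item For $A_n$, we have $c=\nu_p$ and $n_p=\nu_p-j$.
\item For $D_n$, we have $c=2n-2<2\nu_p$ and $n_p=\nu_p-j/2$.
\item For $E_6$, $E_7$, $E_8$, the values $j/c<1/2$ are $(1,4,5)/12$, $(1,5,7)/18$ and $(1,7,11,13)/30$. For the $i$-th of them, $n_p=n-i+1\geq n(1-j/c)$. Also $n\geq\nu_p$.
\end{itemize}
This proves (\ref{np}).

We bound $\sum n_p$ by the topological form of Varchenko's spectral estimate. Let $X'$ be the $d$-fold cyclic covering branched along $\bar H'$. By Lemma \ref{inj} and duality, the $\zeta$-eigenspace of its homology is concentrated in degree $2$. Its dimension is $\chi(\CP^2\setminus\bar H')=d^2-3d+3$. By Rokhlin's formula \cite{Ro}, its signature is $1-2\alpha(1-\alpha)d^2$. So its negative index is
$$b^-=\tfrac12(d-1)(d-2)+\alpha(1-\alpha)d^2 .$$

The manifold $X'$ contains disjoint Milnor fibres $M_p$ of the singularities $z^d=f$. By Steenbrink's theorem \cite{St}, the intersection form is negative semidefinite on a subspace of $H_2(M_p)_\zeta$ whose dimension is the number of spectral numbers of $f$ in $[\alpha,1+\alpha]$. This number is $n_p$.

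The kernel of $\bigoplus H_2(M_p)\to H_2(X')$ is a quotient of $H^1(X'\setminus\bigcup M_p)$. Its $\zeta$-part therefore has dimension at most $r\leq d-2$. Consequently
$$\sum n_p\leq b^-+d-2<\bigl(\tfrac12+\alpha-\alpha^2\bigr)d^2=\bigl(\tfrac32-\alpha-(1-\alpha)^2\bigr)d^2 .$$
Together with (\ref{r}) and (\ref{np}), this gives
$$r+1<\frac{3/2-\alpha}{(1-\alpha)^2}\leq24 . \eqno\qedhere$$
\end{proof}

The bound $12M$ needs one more local fact.

\begin{lem}\label{local}
If $m=m_p\geq3$ and $\kappa_p<m^2$, then $\nu_p\leq\kappa_p-1$.
\end{lem}

\begin{proof}
For $\tau<1$, all $m$ roots form one cluster. Since
$$m(m-1)-\frac{m-2}{m-1}m^2>1,$$
it suffices to prove that $\rho_p\leq m-2$.

The local braid is conjugate to $\Theta_m\beta$, where $\beta$ is the braid of the series $v_i/u$. It is a positive word of length $\kappa_p-m(m-1)\leq m-1$. The action of $B_m$ on tuples of affine maps $z\mapsto\zeta z+a_i$ is the Burau representation on $\C^m$. The fixed space of the local braid is the space of cocycles, of dimension $\rho_p+1$. So if $\rho_p\geq m-1$, the braid $\Theta_m\beta$ acts trivially.

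Then $\beta$ acts as $\Theta_m^{-1}$, that is, by
$$a_i\mapsto\zeta^ma_i+(1-\zeta)\sum_j\zeta^{j-1}a_j .$$
This matrix is not block diagonal. Hence $\beta$ contains every generator, and so contains each exactly once. The link of $p$ is then the torus knot of type $(m,m+1)$. Its Alexander polynomial has simple roots, so $\rho_p\leq1<m-1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{alg}]
By Lemma \ref{nondeg} and Proposition \ref{main}, inequality (\ref{r}) holds. By (\ref{kappa}), its right side is at most $d^2-d-d^*$. This gives the first statement.

We use Langer's orbifold Bogomolov--Miyaoka--Yau inequality \cite[(11.1.1), (0.2.3), \S11.2]{La}. Let $\lambda$ be rational with $3/d\leq\lambda\leq1/M$, so that the pair $(\CP^2,\lambda\bar H)$ is log canonical. The inequality states that
\begin{equation}\label{langer}
\sum_p\gamma_p\leq\Bigl(1-\frac\lambda3\Bigr)d^2-d,\qquad\gamma_p=\mu_p-1+\frac{1-e_{\rm orb}(p)}\lambda .
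\end{equation}
The local orbifold Euler number satisfies $e_{\rm orb}(p)\leq(1-\lambda m_p/2)^2$. For a cusp it equals $1-2\lambda$ if $\lambda\leq\frac16$, and $\frac32(\frac56-\lambda)^2$ if $\frac16\leq\lambda\leq\frac56$. Thus $\gamma_p\geq\kappa_p-\lambda m_p^2/4>0$ at every singular point, and at a cusp
$$\gamma_p=3-\frac3{2\lambda}\max\bigl(0,\lambda-\tfrac16\bigr)^2 .$$

Suppose that $\bar H$ has only nodes and $k$ cusps. If $d<9$, then $r\leq d-2<12$. Otherwise take $\lambda=1/3$. Then (\ref{langer}) gives $\frac{23}8k<\frac89d^2$, and (\ref{r}) gives
$$\frac r{r+1}\leq\frac{3k}{d^2}<\frac{64}{69}.$$
Hence $r\leq12$.

In the general case we may assume $M\geq2$, and also $d\geq3M$, since $r\leq d-2$. Take $\lambda=1/M$. We claim that $\gamma_p\geq(1-\lambda/4)\nu_p$ for all $p$. This is immediate if $\kappa_p\geq m_p^2$, and for nodes, where $\nu_p=0$. For a cusp, $\lambda\leq1/2$ gives $\gamma_p\geq3-2\lambda/3$, which suffices. At all other points Lemma \ref{local} applies. Using $m_p^2\leq\kappa_p+m_p$, we get
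$$\gamma_p\geq(1-\lambda/4)\kappa_p-1/4\geq(1-\lambda/4)(\kappa_p-1)\geq(1-\lambda/4)\nu_p .$$
Now (\ref{r}) and (\ref{langer}) yield $(1-\lambda/4)\frac r{r+1}<1-\lambda/3$, that is, $r+1<12M-3$.
\end{proof}

\section{Three examples}

\begin{ex}
The bound in Theorem \ref{hur}$(c)$ is attained for $r=1,2,3$ in every degree divisible by $6$. For $r=4$ and $d=12$ it gives the least possible number of cusps.
\end{ex}

There are sextics with $6$, $8$ and $9$ cusps for which $r=1$, $2$ and $3$ respectively \cite{Kl}. Take their preimages under a generic map $\CP^2\to\CP^2$ given by forms of degree $n$. These have degree $6n$ and $6n^2$, $8n^2$ and $9n^2$ cusps. Pullback by a finite map is injective on $V$, so equality holds. For $r=4$ and $d=12$ the bound is $k\geq38.4$, and the curve of \cite{CL} has $39$ cusps.

\begin{ex}
For $M\geq3$ there are algebraic curves of arbitrarily large degree with singular points of multiplicity $M$ and $r\geq M-2$.
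\end{ex}

Take $M$ smooth members of a generic pencil of curves of degree $n$, and let $\zeta^M=1$. The complement maps, with connected generic fibre, onto a line with $M$ punctures. This gives $M-2$ independent classes in $V$. So the bound $12M$ is optimal up to the constant factor.

\begin{ex}
For every $r$ there is an irreducible Hurwitz curve with $\Delta(t)=(t^2-t+1)^r$ and only ordinary singular points of multiplicity $12$. For $r\geq144$, no algebraic curve of any degree with such singular points has this Alexander polynomial.
\end{ex}

This follows from Theorem \ref{real} with $e=6$ and from Theorem \ref{alg}. Thus the bound $r<12M$ does not extend to all Hurwitz curves.

\end{document}
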